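\documentclass[leqno,12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ass}[equation]{Assumption}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\par\bigskip}
\newcommand{\R}{{\mathbf R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}
\title{Active sets, ordered partitions, and uniform finiteness for subgradient curves}
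\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subgradient curve can reach an active manifold, leave it, and come back. For semi-algebraic objectives, we bound the number of such events in terms only of the dimension and the number and degrees of the polynomials involved. The coefficients, the initial point and the time horizon play no role. The bound follows from a structure theorem: every finite semi-algebraic partition has a finite semi-algebraic refinement whose parts all subgradient curves must visit in one fixed order. The theorem needs no convexity or regularity, and holds for families of closed functions definable in any polynomially bounded o-minimal structure. For smooth objectives it gives a uniform version of the gradient finiteness conjecture, and a bound on the total curvature of polynomial gradient trajectories depending only on degree and dimension.
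\end{abstract}

\section{Introduction}
Descent dynamics often find the active set of a solution long before they find the solution. The theory of identifiable sets \cite{ident} explains why, and Lewis and Tian \cite{LT} carried it into continuous time: a convergent subgradient curve of a primal lower nice function eventually stays in any closed set that is identifiable at its limit. Results of this kind describe the end of a trajectory. We ask what can happen on the way.

Take a small constant $\epsilon>0$ and the function on $\R^2$ given by
\[
f(u,v)~=~\tfrac12u^2+\epsilon\big(|v|+2u(2-u)v\big).
\]
The axis $v=0$ is identifiable at the local minimizer $(0,0)$. The subgradient curve from $(2,0)$ slides along this axis, leaves it when $2u(2-u)$ passes $1$, and later returns. For other coefficients, and in higher dimensions, a curve might conceivably wind around an active manifold, or bounce on it, as often as we please. We show that it cannot.

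\begin{thm}[The semi-algebraic case]\label{intro}
Consider a closed semi-algebraic function $f\colon\R^n\to(-\infty,+\infty]$ and a finite semi-algebraic partition of its domain. The partition has a semi-algebraic refinement $Q_1,\ldots,Q_N$ such that every subgradient curve satisfies
\[
x(t)\in Q_i,\quad x(t')\in Q_j,\quad t\le t'\qquad\Rightarrow\qquad i\le j.
\]
The number $N$ has a bound depending only on $n$ and on the number and degrees of the polynomials describing the graph of $f$ and the original partition.
\end{thm}

\noindent
The original partition might record the active constraints, a sparsity pattern, or the rank of a matrix. That information then changes at most $N-1$ times along any subgradient curve, however degenerate or badly conditioned the problem. Nonasymptotic identification results such as \cite{diaz} measure a different quantity, the time to identification, and do depend on conditioning.

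The smooth case has a long history. Bounded gradient trajectories of definable functions have finite length \cite{kurdyka}, uniformly in families \cite{dacunto}, and the underlying inequality extends to subgradients \cite{BDLS}. Thom's conjecture on the convergence of secants was proved in \cite{KMP}, and extended to polynomially bounded structures in \cite{KP} and recently to all o-minimal structures in \cite{DJK}. The stronger {\em finiteness} or {\em non-oscillation conjecture}, associated with Moussu and Kurdyka, asserts that a convergent analytic gradient trajectory eventually stays inside or outside any given subanalytic set. Known cases include functions of order two in three variables \cite{sanz} and isolated surface singularities \cite{GS}. For the intermediate Arnold--Thom conjecture, on the convergence of tangents, see \cite{CM}.

Those conjectures concern the tail of one trajectory, and both follow from our main result. Uniformity is a separate matter. Each forward trajectory of the system $w'=izw$, $z'=-z$ on ${\mathbf C}\times\R$ lies on a compact analytic arc, and so does not oscillate, yet it can cross a fixed plane about $|z(0)|/\pi$ times. We know of no earlier uniform bound on crossings for general polynomial gradients in dimension three or more. Theorem \ref{intro} moreover certifies the bound by finitely many semi-algebraic invariant sets, although the curves themselves are transcendental. For polynomial objectives the certificate can be found by an algorithm.

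The proof studies invariant sets in place of individual curves. If definable invariant sets failed to generate all definable sets, they would leave some filter undecided. We rule this out by an induction on dimension, in which a family of moving spheres turns the motion normal to a manifold into an exact gradient system. Three ingredients adapt earlier ideas: the talweg construction of \cite{kurdyka}, the bound on the speed of a moving tame set in \cite{sweep}, and the analysis of thin bands around critical values in \cite{KMP}.

Part \ref{one} fixes the setting in Section \ref{setting}, and states the main theorem and its consequences in Section \ref{results}. Part \ref{two} contains the proof. Section \ref{filters} makes the reduction to filters, Section \ref{spheres} builds a Lyapunov function, and Section \ref{induction} carries out the induction.

\part{Ordered partitions}\label{one}

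\section{Subgradient curves in definable families}\label{setting}
We fix a polynomially bounded o-minimal structure on the real field, for example the semi-algebraic or the globally subanalytic sets. We use the standard theory \cite{vdD,vdDM}: smooth cell decomposition, definable choice, uniform finiteness, Sard's theorem, and the fact that the frontier of a set has smaller dimension than the set. We also use {\em fiberwise continuity} \cite[Chapter 6]{vdD}: a definable function of $(b,s)$ that is continuous in $s$ is jointly continuous over each part of some finite definable partition of the $b$-space.

Consider a definable family of closed functions $f_p\colon\R^n\to(-\infty,+\infty]$, and set
\[
\Omega~=~\{(p,x):x\in\dom f_p\}.
\]
We suppress the parameter, under the following convention. {\bf Every set and function may depend on $p$, and ``definable'' means jointly definable.} Closures, distances, dimensions and derivatives are taken with $p$ fixed. Constants, and the bounds on bounded functions, are independent of $p$. The letter $C$ denotes a constant that may change from line to line.

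We write $\partial f$ for the limiting subdifferential \cite{VA}, and $\partial_cf\supset\partial f$ for the Clarke subdifferential, as in \cite{BDLS}.

\begin{defn}\label{curve}
{\rm
A {\em subgradient curve} is a locally absolutely continuous map $x(\cdot)$ from an interval into $\dom f$ such that $f\circ x$ is continuous and $x'(t)\in-\partial_cf(x(t))$ for almost all $t$.
}
\end{defn}

\noindent
The continuity of $f\circ x$ is automatic if $f$ is continuous on its domain. In general it cannot be dropped. If $f$ is arclength along the boundary of a square, measured from one corner, then running around the square forever satisfies the inclusion almost everywhere.

\begin{lem}[Projection formula]\label{projection}
Any finite definable partition of $\Omega$ has a finite refinement into definable ${\mathcal C}^2$ manifolds $\M$, on each of which $f$ and finitely many given definable functions are ${\mathcal C}^2$, and
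\[
\ip{\nabla_\M f(x)}{\zeta}=\ip{y}{\zeta}\qquad\mbox{for all }x\in\M,~y\in\partial_cf(x),~\zeta\in T_x\M .
\]
\end{lem}

\pf
For fixed $p$, some finite definable stratification of $\dom f$ satisfies this formula \cite[Proposition 4 and Corollary 9]{BDLS}, and the formula passes to submanifolds of the strata. Hence, on any definable manifold where $f$ is smooth, the formula fails only on a subset of smaller dimension. That subset is definable jointly with $p$. We remove its closure and continue by downward induction on dimension.
\finpf

We fix one such partition, and call its members {\em strata}. The velocity of an absolutely continuous curve is tangent to a given manifold at almost all times at which the curve lies in it. A subgradient curve therefore satisfies $x'=-\nabla_\M f(x)$ at almost all times at which it lies in the stratum $\M$.

\begin{lem}[Descent]\label{descent}
Along any subgradient curve, $f\circ x$ is locally absolutely continuous, with derivative $-|x'|^2$ almost everywhere.
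\end{lem}

\pf
Local extensions of $f$ from the strata cover the time interval by countably many Borel sets $I_j$ on which $g=f\circ x$ agrees with an absolutely continuous function $g_j$, and $g_j'=-|x'|^2$ almost everywhere on $I_j$. Thus $g$ maps null sets to null sets. Furthermore, almost every value $y$ is taken only at density points of sets $I_j$ at which $g_j'<0$. If $g(t_1)<y<g(t_2)$ for such a value and times $t_1<t_2$, then the last time in $[t_1,t_2]$ with $g=y$ gives a contradiction. So $g$ is nonincreasing, and the Banach--Zarecki theorem completes the proof.
\finpf

Polynomial boundedness enters only through the next estimate.

\begin{lem}[Logarithmic derivatives]\label{log}
For any definable function $k$ on $\R^d$, there is a closed definable set $Y$ of dimension less than $d$ outside which $k$ is ${\mathcal C}^1$ and
$|\nabla k|\le C|k|/\dist(\cdot,Y)$.
\end{lem}

\pf
Single out one coordinate $t$, and denote the others, together with $p$, by $w$. The preparation theorem \cite[Theorem 2.1]{vdDS} gives a finite definable cover on each member of which both $k$ and $\partial_tk$ (set to zero where undefined) have the form $A(w)|t-\theta(w)|^\alpha V(w,t)$, with $\alpha$ constant, $A,\theta,V$ definable, and $|V-1|<\frac12$. On each line, mark the points $\theta(w)$, the boundary points of the members of the cover, and the points where $k(w,\cdot)$ is not ${\mathcal C}^1$. If $t$ has distance $\delta>0$ from these finitely many points, then $k$ and $\partial_tk$ vary by bounded factors on $[t,t+\delta/2]$. The mean value theorem gives $\delta|\partial_tk|\le C|k|$. Let $Y$ be the closure of the set of all marked points, for all coordinates, together with the points near which $k$ is not ${\mathcal C}^1$.
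\finpf

\section{The ordering theorem}\label{results}
\begin{defn}
{\rm
A set $E\subset\Omega$ is {\em absorbing} if every subgradient curve that meets $E$ remains in $E$ from then on. A partition $Q_1,\ldots,Q_N$ of $\Omega$ is {\em ordered} if each union $Q_i\cup\cdots\cup Q_N$ is absorbing.
}
\end{defn}

\begin{thm}[Ordered partitions]\label{main}
Every definable subset of $\Omega$ is a finite Boolean combination of definable absorbing sets. Consequently, every finite definable partition of $\Omega$ has a finite definable ordered refinement.
\end{thm}

\noindent
The second claim follows from the first. If the absorbing sets $E_1,\ldots,E_k$ generate all members of the partition, then the level sets of $\sum_j2^j{\mathbf 1}_{E_j}$ form an ordered refinement. Theorem \ref{intro} also follows, because the semi-algebraic data described by a given number of polynomials of given degrees form finitely many definable families. We prove the first claim in Part \ref{two}, and turn now to consequences.

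\begin{cor}[Uniform finiteness]\label{uniform}
Given a finite definable partition of $\Omega$ and finitely many definable functions $g_j\colon\Omega\to\R$, there is a number $N$ with the following property. For every $p$, the time interval of every subgradient curve of $f_p$ splits into at most $N$ points and intervals. On each interval the curve stays in one member of the partition, it is a classical solution of $x'=-\nabla_\M f(x)$ on one stratum $\M$, and each function $g_j\circ x$ is continuous and monotone.
\end{cor}

\pf
Using Lemma \ref{projection}, refine both the partition and the strata into manifolds on which the functions $g_j$ are smooth. Subdivide each manifold by the signs of the inner products of the Riemannian gradients of $g_j$ and $f$, and apply Theorem \ref{main}. The times that a curve spends in one part of an ordered partition form an interval.
\finpf

By the {\em total curvature} of a piecewise smooth curve we mean the spherical length traced by its unit tangent, including the angles at corners and ignoring times when the curve is at rest.

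\begin{cor}[Total curvature]\label{curvature}
The subgradient curves of the functions $f_p$ have uniformly bounded total curvature. In particular, the total curvature of any gradient trajectory of a polynomial has a bound depending only on the degree and the number of variables.
\end{cor}

\pf
Apply Corollary \ref{uniform} to the set where $\nabla_\M f=0$ and to the coordinates of $\nabla_\M f/|\nabla_\M f|$ (extended by zero), where $\M$ is the stratum through the point. Each interval contributes at most $2n$, and each corner at most $\pi$.
\finpf

These results apply to an analytic function on a compact ball, and, by Nash's analytic embedding theorem \cite{nash}, to an analytic function on any compact analytic Riemannian manifold. Thus a single number bounds how often the gradient trajectories can enter a given subanalytic set. For one trajectory, we obtain non-oscillation and the convergence of tangents.

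We next return to identification. A closed set containing $\bar x\in\dom f$ is {\em identifiable} at $\bar x$ if no sequence outside it satisfies $x_k\to\bar x$, $f(x_k)\to f(\bar x)$ and $\dist(0,\partial f(x_k))\to0$ \cite[Section 3]{LT}. For definable objectives, the identification statement in \cite[Theorem 9.2]{LT} needs no primal lower nice assumption.

\begin{cor}[Identification]
Suppose that a subgradient curve on $[0,\infty)$ satisfies $x'\in-\partial f(x)$ almost everywhere, that $x(t)\to\bar x\in\dom f$, and that $f(x(t))\to f(\bar x)$. Then $x'(t)\to0$, and the curve eventually stays in any closed set identifiable at $\bar x$.
\end{cor}

\pf
By Corollary \ref{uniform}, the speed $|\nabla_\M f(x(t))|$ is eventually monotone. By Lemma \ref{descent} it is square integrable, so it tends to zero. The curve therefore lies in the identifiable set at almost all large times, and hence at all large times.
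\finpf

Our proof uses compactness, and yields no formula for $N$. For polynomials, however, the invariant sets make a bound computable.

\begin{cor}[Computability]
Given $n$ and $d$, one can compute a number $N$ such that, for all polynomials $f,g$ of degree at most $d$ on $\R^n$, the sign of $g$ changes at most $N$ times along any solution of $x'=-\nabla f(x)$.
\end{cor}

\pf
Treating the coefficients of $f$ and $g$ as variables with zero velocity gives one polynomial vector field with rational coefficients. Fix a Boolean formula in polynomial inequalities of given degrees with unknown coefficients. By \cite{LZZ}, forward invariance of the resulting set is a computable first-order condition on those coefficients. Tarski's procedure thus decides whether an ordered partition compatible with the sign of $g$ exists in any given format. By Theorem \ref{main}, a search through all formats terminates.
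\finpf

\noindent
We do not address explicit growth rates for $N$, structures that are not polynomially bounded, or algorithms in discrete time.

\part{Proof of the ordering theorem}\label{two}

\section{Absorbing sets and filters}\label{filters}
All filters in this part are proper filters of definable sets. Limits along a filter have their usual meaning. We write $g=O(h)$ if $|g|\le C|h|$ on some member, and $g=o(h)$ if, for each real $\epsilon>0$, we have $|g|\le\epsilon|h|$ on some member. A filter {\em decides} a set if it contains the set or its complement. Given an ultrafilter, the definable functions, identified when they agree on a member, form an ordered field in which every element has a limit in $[-\infty,+\infty]$.

Fix an ultrafilter on $\Omega$. Let $\F$ be the filter generated by those of its members that are absorbing or have absorbing complement. We shall prove the following.

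\begin{prop}\label{ultra}
The filter $\F$ decides every definable set.
\end{prop}

\noindent
This implies Theorem \ref{main}. Indeed, $\F$ then equals the original ultrafilter. Hence every ultrafilter containing a definable set $A$ also contains a subset of $A$ that is a Boolean combination of definable absorbing sets. The space of ultrafilters containing $A$ is compact, so finitely many such subsets cover $A$.

The advantage of $\F$ is that invariance need only be checked locally. We call a set $E\subset D$ {\em absorbing in $D$} if no subgradient curve contained in $D$ can leave $E$.

\begin{lem}[Localization]\label{local}
Consider any member $D$ of $\F$.
\begin{itemize}
\item[{\rm (a)}] The filter $\F$ decides every definable set that is absorbing in $D$.
\item[{\rm (b)}] Any bounded definable function that is nonincreasing along all subgradient curves contained in $D$ converges along $\F$.
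\end{itemize}
\end{lem}

\pf
Absorbing sets are closed under unions and intersections, so $D$ contains a member of $\F$ of the form $E_1\setminus E_2$, with $E_1,E_2$ absorbing. A curve with both endpoints in $E_1\setminus E_2$ lies entirely in that set. Hence, if $E$ is absorbing in $D$, then $E_2\cup(E\cap E_1)$ is absorbing, and is therefore decided. It agrees with $E$ on $E_1\setminus E_2$, which proves (a). For (b), apply (a) to the sublevel sets.
\finpf

\noindent
In particular, $\F$ decides every definable condition on the parameter $p$.

\section{Moving spheres and a Lyapunov function}\label{spheres}
This section is independent of $\F$. Consider a definable ${\mathcal C}^2$ manifold $B\subset\R^n\times(0,\infty)$, whose points $b=(z,R)$ we think of as a center and a radius. Consider also an ultrafilter $\V$ on $B$ containing no set of smaller dimension, and its field of functions $K$. Each element of $K$ is ${\mathcal C}^1$ on some open member of $\V$. Gradients on $B$ are Riemannian.

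\begin{ass}\label{scale}
{\rm Every $k\in K$ satisfies $R|\nabla k|=O(k)$.}
\end{ass}

Define $\nu(u)=\big(u,\frac12(|u|^2-1)\big)\in\R^{n+1}$ for $u\in\R^n$, and
\[
S~=~\big\{(b,u):~|u|\le2,~~\nu(u)\perp T_bB,~~z+Ru\in\dom f\big\}.
\]
We regard $f$ as a function on $S$, with value $f(z+Ru)$. A {\em lifted curve} is a locally absolutely continuous curve $(b(t),u(t))$ in $S$ for which $z+Ru$ is a subgradient curve. Our goal is the following result.

\begin{prop}[Lyapunov function]\label{lyapunov}
Under Assumption \ref{scale}, there exist an open member $B_0$ of $\V$, definable ${\mathcal C}^1$ functions
\[
c^1<m_1<c^2<\cdots<m_{l-1}<c^l
\]
on $B_0$, and a bounded definable function $\Phi(b,s)$ on $B_0\times\R$, with the following properties. Set $m_0=-\infty$ and $m_l=+\infty$. Then $\Phi$ is nondecreasing in $s$, it is continuous on each {\em slab} $\{m_{i-1}(b)\le s<m_i(b)\}$, and along every lifted curve over $B_0$:
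\begin{itemize}
\item[{\rm (a)}] each inequality $f<m_i(b)$, once true, remains true;
\item[{\rm (b)}] for all times $t_1\le t_2$, with $i$ the index of the slab containing $(b,f)$,
\[
\int_{t_1}^{t_2}\Big(|u'|+\frac{|f-c^i|}{R^2}+\frac{|b'+\nabla c^i|}{R}\Big)\,dt~\le~\Phi(b,f)\big|_{t_1}-\Phi(b,f)\big|_{t_2}.
\]
\end{itemize}
\end{prop}

\noindent
In words, $u$ has bounded length, while $b$ follows the gradient flow of one of finitely many functions, up to an integrable error.

For the rest of the section, assertions hold over a suitable member of $\V$, which we shrink finitely often. Assertions involving velocities hold along all lifted curves over that member, at almost all times. The symbol $o(1)$ denotes an element of $K$ with limit zero.

A {\em gauge} is a seminorm on the tangent spaces of $B$ of the form
\[
\gamma(\beta)~=~\sum_j|\ip{\nabla G_j}{\beta}|,
\]
for finitely many bounded elements $G_j\in K$. Sums and positive multiples of gauges are gauges. Applying Assumption \ref{scale} to $G_j-\lim G_j$, and then to $k\in K$, shows
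\begin{equation}\label{small}
\gamma(\beta)\le o(1)\frac{|\beta|}{R}\qquad\mbox{and}\qquad\gamma(\nabla k)\le o(1)\frac{|k|}{R^2}.
\end{equation}

A {\em sheet} is a definable ${\mathcal C}^1$ manifold $W\subset S$ that projects submersively onto an open member of $\V$, and that the map $z+Ru$ sends into a single stratum. By cell decomposition and Sard's theorem, any definable subset of $S$ is, over a member of $\V$, a finite disjoint union of sheets. We write $W_b$ for the fiber over $b$, and $(\beta,\eta)$ for tangent vectors of $W$, calling $\eta$ a {\em lift} of $\beta$. While a lifted curve lies in $W$, the vector $u'$ is a lift of $b'$.

\begin{lem}[Equation of motion]\label{motion}
There is a gauge $\gamma_0$ with the following property. While a lifted curve lies in a sheet, there is a vector $a\in T_bB$ with $|a|\le\gamma_0(b')$ such that all tangent vectors of the sheet satisfy
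\[
df(\beta,\eta)~=~-\ip{b'-Ra}{\beta}-R^2\ip{u'}{\eta}.
\]
\end{lem}

\pf
For $\beta=(\xi,\sigma)\in T_bB$, put $h(\beta)=\xi+\sigma u$. The condition $\nu(u)\perp\beta$ says $2\ip{\xi}{u}=\sigma(1-|u|^2)$, so $|h(\beta)|^2=|\xi|^2+\sigma^2$. Thus $h$ is a linear isometry. Differentiating the same condition along a tangent vector $(\beta,\eta)$ gives
\[
\ip{\eta}{h(\tilde\beta)}~=~\ip{D\nu(u)\eta}{\tilde\beta}~=~-\ip{\nu(u)}{\mathrm{II}(\beta,\tilde\beta)}\qquad(\tilde\beta\in T_bB),
\]
where $\mathrm{II}$ is the second fundamental form of $B$. The map $z+Ru$ has derivative $h(\beta)+R\eta$. By Lemma \ref{projection} and the symmetry of $\mathrm{II}$,
\begin{align*}
df(\beta,\eta)&=-\ip{h(b')+Ru'}{h(\beta)+R\eta}\\
&=-\ip{b'}{\beta}+2R\ip{\nu(u)}{\mathrm{II}(b',\beta)}-R^2\ip{u'}{\eta}.
\end{align*}
Finally, $\mathrm{II}(b',\beta)=(D_{b'}\Pi)\beta$, where $\Pi$ is the orthogonal projector onto $T_bB$. The entries of $\Pi$ are bounded elements of $K$, and $\nu(u)$ is bounded, so the result follows.
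\finpf

\begin{lem}[Lifts]\label{lifts}
Consider a definable ${\mathcal C}^1$ function $g$ on a sheet $W$.
\begin{itemize}
\item[{\rm (a)}] If $g$ is bounded, then there is a gauge $\gamma$ such that, at every point of $W$, every $\beta$ has a lift satisfying $|\eta|+|dg(\beta,\eta)|\le\gamma(\beta)$.
\item[{\rm (b)}] If $g$ vanishes nowhere or everywhere, then, at every point of $W$, every $\beta$ has a lift satisfying $|\eta|\le C|\beta|/R$ and $|dg(\beta,\eta)|\le C|g||\beta|/R$.
\end{itemize}
\end{lem}

\pf
(a) For $u\in W_b$, let $|\beta|_u$ be the minimum of $|\eta|+|dg(\beta,\eta)|$ over the lifts of $\beta$ at $(b,u)$. This is a seminorm on $T_bB$. Any definable section $\sigma(b)\in W_b$ provides the lifts $D\sigma(b)\beta$. Since $\sigma$ and $g(b,\sigma(b))$ are bounded, $|\cdot|_{\sigma(b)}$ is dominated by a gauge. It follows that $|\beta|_u\le|\beta|/R$ for all $u$ and $\beta$, since otherwise definable choice gives a section contradicting (\ref{small}).

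The linear functionals dominated by at least one of the seminorms $|\cdot|_u$, for $u\in W_b$, therefore form a bounded set. From this set choose, definably in $b$, a basis $\ell_1,\ldots,\ell_k$ of its span whose volume is at least half the supremum over all such bases. Choose also sections $\sigma_j$ such that $|\cdot|_{\sigma_j(b)}$ dominates $\ell_j$. By Cramer's rule, every functional in the set is a combination of the $\ell_j$ with coefficients in $[-2,2]$. Hence $|\beta|_u\le2\sum_j|\beta|_{\sigma_j(b)}$, which proves (a).

(b) If $g=0$, use (a) and (\ref{small}). Otherwise define $|\cdot|_u$ with $dg/g$ in place of $dg$, and set $q(b,u)=R\sup_{|\beta|\le1}|\beta|_u$. By Assumption \ref{scale}, $q$ is $O(1)$ along every definable section. We may suppose $\dim B>0$. Then some coordinate function is not a real constant in $K$, so $K$ has an element $k\to+\infty$. If $q^*(b)=\sup_uq(b,u)$ were not $O(1)$, a section with $q\ge\min\{k,q^*/2\}$ would give a contradiction.
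\finpf

\begin{lem}[Velocity estimates]\label{velocity}~
\begin{itemize}
\item[{\rm (a)}] For each $c\in K$ there is a constant $C$ such that
\[
\frac{|b'+\nabla c|}{R}~\le~\gamma_0(b')+C|u'|+C\frac{|f-c|}{R^2}.
\]
\item[{\rm (b)}] For each $c\in K$ there is a gauge $\gamma$ such that $|u'|\le\gamma(b')$ whenever $f=c(b)$.
\item[{\rm (c)}] Suppose that $\Lambda(b,s)$ is bounded, definable and ${\mathcal C}^1$ on an open subset of $B\times\R$, with $\partial_s\Lambda\ge0$. Then there is a gauge $\gamma$ such that, while $(b,f)$ lies in that subset,
\[
\Lambda(b,f)'~\le~-R^2\,\partial_s\Lambda\,|u'|\big(|u'|-\gamma(b')\big)+\gamma(b').
\]
\end{itemize}
\end{lem}

\pf
(a) Split $S$ into sheets on which $f-c$ has constant sign. Lemma \ref{motion} gives
\[
\ip{b'+\nabla c}{\beta}~=~R\ip{a}{\beta}-d(f-c)(\beta,\eta)-R^2\ip{u'}{\eta}.
\]
Now use the lift from Lemma \ref{lifts}(b), with $g=f-c$.

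(b) Split the set $\{f=c\}$ into sheets, and choose a lift $\eta$ of $b'$ with $|\eta|\le\gamma(b')$. The vector $(0,u'-\eta)$ is tangent to the sheet, and $f$ is constant on its fibers. Lemma \ref{motion} shows $\ip{u'}{u'-\eta}=0$, so $|u'|\le|\eta|$.

(c) Put $g=\Lambda(b,f)$, and take the lift $\eta$ of $b'$ from Lemma \ref{lifts}(a). Then
\[
g'~=~dg(b',\eta)+\partial_s\Lambda\,df(0,u'-\eta)~=~dg(b',\eta)-R^2\,\partial_s\Lambda\,\ip{u'}{u'-\eta},
\]
and the estimate follows.
\finpf

\begin{lem}[Talweg]\label{talweg}
There exist $c_1<\cdots<c_k$ in $K$, and a bounded continuous definable function $\lambda(b,s)$, nondecreasing in $s$ and ${\mathcal C}^1$ off the graphs of the $c_j$, such that
\[
\min_j|f-c_j|\le CR^2|u'|,\qquad\mbox{and}\qquad R^2|u'|\,\partial_s\lambda(b,f)\ge1\quad\mbox{if }f\notin\{c_1,\ldots,c_k\}.
\]
\end{lem}

\pf
Split $S$ into sheets $W$. Let $\mu(b,s)$ be the infimum of $|\nabla_{W_b}f|$ over all sheets and all points of $W_b$ where $f=s$. Lemma \ref{motion}, with $\beta=0$, gives $\mu(b,f)\le R^2|u'|$.

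For fixed $b$, the function $\mu(b,\cdot)$ has finitely many zeros. Otherwise it vanishes on an interval. We could then choose, definably in $\epsilon>0$ and $s$, a point $u_\epsilon(s)$ with value $s$ and gradient of norm at most $\epsilon$. The curves $u_\epsilon$ have speed at least $1/\epsilon$ almost everywhere. But their coordinates are bounded, with a bounded number of intervals of monotonicity, so this is impossible.

Where $0<\mu<\infty$, choose definably a point $v(b,s)$ with value $s$ and gradient of norm at most $2\mu(b,s)$. By cell decomposition, finitely many graphs $s=c_j(b)$, at least one, divide $B\times\R$ into bands of two kinds. On the first kind, $\mu=+\infty$, and we set $\lambda=0$. On the second, $v$ is ${\mathcal C}^1$, stays in one sheet, and has coordinates $v_i$ monotone in $s$. There $1\le2\mu|\partial_sv|$, so for suitable signs the function $\lambda=2\sum_i\pm v_i$ satisfies $\mu\,\partial_s\lambda\ge1$. Adding bounded elements of $K$ on the various bands makes $\lambda$ continuous in $s$, and hence jointly continuous, by fiberwise continuity. This proves the second inequality.

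After adding more graphs, $\partial_s\lambda$ is monotone in $s$ on each band. Since $\lambda$ is bounded, we deduce $\partial_s\lambda\cdot\min_j|s-c_j|\le C$. The first inequality follows.
\finpf

\noindent{\bf Proof of Proposition \ref{lyapunov}.}
{\em Step 1: the slabs.} Call the gap $\Delta_j=c_{j+1}-c_j$ {\em thin} if $\Delta_j\le R^2\gamma(\nabla c_j)$ for some gauge $\gamma$. Otherwise call it {\em wide}, in which case $R^2\gamma(\nabla c_j)=o(\Delta_j)$ for every gauge.

Consider a wide gap, and put $\theta=(f-c_j)/\Delta_j$. While $\frac13<\theta<\frac23$, Lemma \ref{talweg} gives $\Delta_j\le CR^2|u'|$. For any gauge $\gamma\ge\gamma_0$, inequality (\ref{small}) and Lemma \ref{velocity}(a) then show
\[
\gamma(b')~\le~\gamma(\nabla c_j)+o(1)\big(\gamma(b')+|u'|\big),
\]
whence $\gamma(b')\le o(1)|u'|$. By Lemma \ref{velocity}(c), we have $\theta'\le-(1/C-o(1))|u'|\le0$. Since $\theta$ is locally absolutely continuous, the inequality $\theta<\frac12$ persists. Taking for the functions $m_i$ the midpoints of the wide gaps, we obtain (a).

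Now fix a slab, and let $c=c^i$ be the least of the $c_j$ in it. The gaps between the $c_j$ in this slab are thin. By induction, using the second inequality in (\ref{small}), these $c_j$ all lie within $R^2\gamma_1(\nabla c)$ of $c$, for some gauge $\gamma_1\ge\gamma_0$. By Lemma \ref{talweg}, throughout the slab,
\begin{equation}\label{near}
|f-c|/R^2~\le~C|u'|+\gamma_1(\nabla c).
\end{equation}
For any gauge $\gamma\ge\gamma_1$, inequality (\ref{small}) and Lemma \ref{velocity}(a) now bound $\gamma(b'+\nabla c)$ by $o(1)(|u'|+\gamma(b')+\gamma(\nabla c))$. The triangle inequality improves this to
\begin{equation}\label{compare}
\gamma(b'+\nabla c)~\le~o(1)\big(|u'|+\min\{\gamma(b'),\gamma(\nabla c)\}\big).
\end{equation}
In particular, the integrand in (b) is at most $C(|u'|+\gamma_1(b'))$.

\smallskip
{\em Step 2: the motion of $u$ in one slab.} Choose a gauge $\gamma_2\ge\gamma_1$ for which Lemma \ref{velocity}(c) holds for $\lambda$. For a large constant $M$, put $\delta=MR^2\gamma_2(\nabla c)$. When $|f-c|>\delta$, the value $f$ is none of the $c_j$, and (\ref{near}) and (\ref{compare}) give $\gamma_2(b')\le|u'|/4$. By Lemma \ref{talweg},
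\begin{equation}\label{outside}
\lambda(b,f)'~\le~-\tfrac12|u'|\qquad\mbox{when }|f-c|>\delta.
\end{equation}

If $\delta>0$ in $K$, put $\theta=(f-c)/\delta$. Choose $\gamma_3\ge\gamma_2$ for which Lemma \ref{velocity}(c) holds for $\theta$ on the band $|\theta|<1$. Set $w=\gamma_3(\nabla c)$ and $\kappa=\delta/(R^2w)$, so that $0<\kappa\le M$. By (\ref{compare}), we have $\gamma_3(b')\le2w+|u'|/2$. On the band, therefore,
\begin{align*}
(\kappa\theta)'~&\le~-\frac{|u'|^2}{2w}+2|u'|+M\gamma_3(b')+|\kappa'|\\
&\le~-|u'|+\tfrac92w+M\gamma_3(b')+|\kappa'|.
\end{align*}
Inequality (\ref{compare}) also gives $w\le2\gamma_3(b')+o(1)|u'|$, and $\kappa$ is a bounded element of $K$. Hence, for some gauge $\gamma_4$,
\begin{equation}\label{inside}
(\kappa\theta)'~\le~-\tfrac12|u'|+\gamma_4(b')\qquad\mbox{when }|f-c|<\delta.
\end{equation}

Let $\chi$ denote the projection of $\R$ onto $[-1,1]$, and define
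\[
\Lambda(b,s)=\big[\lambda(b,s)-\lambda(b,c+\delta)\big]^+-\big[\lambda(b,c-\delta)-\lambda(b,s)\big]^++\kappa\,\chi\Big(\frac{s-c}{\delta}\Big),
\]
omitting the last term if $\delta=0$. This function is bounded, continuous, and nondecreasing in $s$. The derivatives of the bounded elements $\kappa$ and $\lambda(b,c\pm\delta)$ of $K$ are dominated by a gauge of $b'$. So is $|u'|$ when $f=c\pm\delta$, by Lemma \ref{velocity}(b). With (\ref{outside}) and (\ref{inside}), this yields a gauge $\gamma\ge\gamma_1$ such that lifted curves in the slab satisfy
\begin{equation}\label{length}
\tfrac12\int_{t_1}^{t_2}|u'|\,dt~\le~\Lambda|_{t_1}-\Lambda|_{t_2}+\int_{t_1}^{t_2}\gamma(b')\,dt.
\end{equation}
To justify the integration, replace each positive part $[y]^+$ in $\Lambda$ by $[y-\epsilon]^+$, which is absolutely continuous along the curve, and let $\epsilon\downarrow0$. Here we use that $\partial_s\lambda(b,f)>0$ when $|f-c|>\delta$, so that the relevant positive part is then nonzero.

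\smallskip
{\em Step 3: the motion of $b$.} Write $\gamma(\beta)=\sum_j|\ip{\nabla G_j}{\beta}|$. Since $K$ is ordered, we can change signs so that $\ip{\nabla G_j}{\nabla c}\ge0$ for all $j$. By (\ref{compare}), the bounded function $G=\sum_jG_j$ satisfies
\[
G'~\le~-\gamma(\nabla c)+\gamma(b'+\nabla c)~\le~-\gamma(b')+o(1)\big(|u'|+\gamma(b')\big).
\]
By (\ref{length}), the function $4\Lambda+6G$ therefore decreases by at least $\int(|u'|+\gamma(b'))\,dt$. A constant multiple $\Phi_i$ of it satisfies (b) for curves within the slab. Finally, choose a constant $L>2\max_i\sup|\Phi_i|$, and set $\Phi=\Phi_i+iL$ on slab $i$. The slab index is nonincreasing along curves, by (a), so (b) holds in general.
\finpf

\section{Distances to definable sets}\label{induction}
We return to the filter $\F$. Call a nonempty closed definable set $Z\subset\R^n$ {\em resolved} if either $Z\in\F$, or the complement of $Z$ belongs to $\F$ and the ratio
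\[
\dist(x,Y)/\dist(x,Z)
\]
converges along $\F$ for every definable set $Y\supset Z$. (Membership in $\F$ refers to the intersection with $\Omega$. Since $\F$ decides conditions on $p$, we may assume that any given set is nonempty for all $p$ or for none.) Every definable set is a Boolean combination of closed ones, so the next result implies Proposition \ref{ultra}.

\begin{prop}\label{resolved}
Every nonempty closed definable set $Z$ is resolved.
\end{prop}

\noindent
The proof, by induction on $d=\dim Z$, occupies the rest of the paper.

\subsection*{Reduction to a graph}
Suppose that $Z$ has a resolved subset $Z'$. If $Z'\in\F$, or if the limit of the ratio $\dist(x,Z)/\dist(x,Z')$ is positive, then $Z$ is clearly resolved. It follows that finite unions of resolved sets are resolved.

Decompose $Z$ into smooth cells, and sort the points of the $d$-dimensional cells according to a coordinate $d$-plane onto which the tangent space projects with uniformly bounded inverse. After a further cell decomposition and a permutation of coordinates, we may thus assume that $Z$ is the closure of the graph $Z^\circ$ of a definable ${\mathcal C}^3$ map $\varphi$, with bounded derivative, on an open set $U\subset\R^d$. When $d=0$, this means that $Z$ is a point.

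Write $r=\dist(x,Z)$. By the induction hypothesis and our first observation, we may also assume that each closed definable set $Z'\subset Z$ of dimension less than $d$ has complement in $\F$ and satisfies $r=o(\dist(x,Z'))$. The distance to the empty set is $+\infty$.

Choose definably a nearest point $z\in Z$ to $x$. On a member of $\F$, it has the form $z=(a,\varphi(a))$. Call $Y\subset\R^d$ {\em exceptional} if it is closed and definable, has dimension less than $d$, and contains the boundary of $U$. Put $Z'=Z\cap(Y\times\R^{n-d})$. Following the graph over a shortest segment from $a$ to $Y$ shows $\dist(z,Z')\le C\dist(a,Y)$. Hence, along $\F$,
\begin{equation}\label{generic}
a\notin Y\quad\mbox{and}\quad r=o\big(\dist(a,Y)\big)\qquad\mbox{for every exceptional }Y.
\end{equation}

Given a definable set $A\subset U$, choose an exceptional set $Y$ containing its boundary. On a member of $\F$ we have $2r<\dist(a,Y)$, so all the nearest points to $x$ lie over one open ball disjoint from $Y$. The truth of the statement $a\in A$ is then locally constant in $x$, so $\F$ decides it, by Lemma \ref{local}. Thus $z$ maps $\F$ to an ultrafilter $\U$ on $Z^\circ$ containing no set of smaller dimension. We denote its field by $K_Z$, and regard elements of $K_Z$ as functions of $z$ or of $a$.

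Call a positive element $\rho\in K_Z$ {\em small} if $\rho=o(\dist(a,Y))$ for every exceptional $Y$. By (\ref{generic}), if $r$ is not $o(\rho)$, then $\rho$ is small. Suppose that $\varrho$ is either $r$ or a small element. Lemma \ref{log} and Gronwall's inequality show that each $k\in K_Z$ satisfies
\begin{equation}\label{flat}
k(\tilde a)=(1+o(1))k(a),\qquad\varrho|\nabla k(\tilde a)|=o(k(a)),\qquad\mbox{uniformly for }|\tilde a-a|\le2\varrho.
\end{equation}
Moreover, any given member of $\U$ contains the graph over this ball, for all $x$ in some member of $\F$.

\subsection*{Two systems of coordinates}
{\em Polar coordinates.} Apply (\ref{flat}) to the entries of $D\varphi$. The function $\tilde a\mapsto|x-(\tilde a,\varphi(\tilde a))|^2$ then has positive definite Hessian for $|\tilde a-a|\le2r$. So, on a member of $\F$, the nearest point $z$ is unique, and is a ${\mathcal C}^1$ function of $x$. Where $r>0$, the formulas
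\[
b=(z,r),\qquad u=(x-z)/r
\]
turn subgradient curves into lifted curves for the manifold $B=Z^\circ\times(0,\infty)$.

\smallskip\noindent
{\em Cap coordinates.} Let $\rho$ be small, and consider points $x$ in the {\em cap} $\{r\le\rho(z)\}$. With $\tilde z=(\tilde a,\varphi(\tilde a))$, define
\[
H(\tilde a)~=~\frac{|x-\tilde z|^2+\rho(\tilde a)^2}{2\rho(\tilde a)}\qquad\mbox{for }|\tilde a-a|\le\rho(a).
\]
By (\ref{flat}), the quantities $\rho|D^2\varphi|$, $|\nabla\rho|$ and $\rho|D^2\rho|$ tend to zero uniformly on this ball. Hence $\nabla H(a)\to0$ and $D^2H\succeq I/(2\rho(a))$. So $H$ has a unique critical point $\tilde a$ in the ball. It is a definable ${\mathcal C}^1$ function of $x$, and $|\tilde a-a|=o(\rho)$. Put
\[
b=(\tilde z,\rho(\tilde z)),\qquad u=(x-\tilde z)/\rho(\tilde z).
\]
The equation $\nabla H(\tilde a)=0$ reads
\[
\ip{u}{\xi}+\tfrac12(|u|^2-1)\,d\rho(\xi)=0\qquad\mbox{for all }\xi\in T_{\tilde z}Z^\circ,
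\]
which says that $\nu(u)$ is normal to the graph $B$ of $\rho$. Subgradient curves in the cap thus become lifted curves for this manifold $B$. The ultrafilter $\U$, transferred to $B$, satisfies Assumption \ref{scale}, by (\ref{flat}). Furthermore,
\begin{equation}\label{match}
|u|=r/\rho(z)+o(1),\qquad\mbox{and if }r=\rho(z),\mbox{ then }\tilde z=z\mbox{ and }|u|=1.
\end{equation}

\begin{lem}\label{converge}
Suppose that one of these coordinate systems is defined on a member of $\F$, and that $b$ maps $\F$ to an ultrafilter as in Section \ref{spheres}, satisfying Assumption \ref{scale}. Then $\dist(x,Y)/R$ converges in $[0,+\infty]$ along $\F$, for every definable set $Y$.
\end{lem}

\pf
By Proposition \ref{lyapunov}, the functions $\Phi(b,f)$ and $\Phi(b,f)+u_j$ are nonincreasing along subgradient curves in a member of $\F$. By Lemma \ref{local}, $u$ converges to some $\bar u\in\R^n$. Writing $b=(z,R)$, the ratio in question differs by at most $|u-\bar u|$ from $\dist(z+R\bar u,Y)/R$. This is a definable function of $b$, and so has a limit.
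\finpf

Suppose now that some positive $\rho\in K_Z$ satisfies $r=O(\rho)$ but not $r=o(\rho)$. Then $\rho$ is small, and after we multiply it by a constant, the cap belongs to $\F$. Apply Lemma \ref{converge} in cap coordinates. The limit for $Y=Z$ is finite and nonzero, so $Z$ is resolved. We may therefore assume
\begin{equation}\label{gap}
r=O(\rho)\quad\Rightarrow\quad r=o(\rho)\qquad\mbox{for all positive }\rho\in K_Z.
\end{equation}

\subsection*{A gap between scales}
Call a positive element $\rho\in K_Z$ {\em high} if $r=O(\rho)$, and {\em low} otherwise. By (\ref{gap}), both classes are closed under multiplication by positive constants. By cell decomposition, the sets
\begin{equation}\label{basic}
\{(z,R):z\in Z_0,~\rho_-(z)<R<\rho_+(z)\},
\end{equation}
with $Z_0\in\U$, with $\rho_-$ low or zero, and with $\rho_+$ high or $+\infty$, generate an ultrafilter $\V$ on $Z^\circ\times(0,\infty)$. It contains no set of smaller dimension.

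We check Assumption \ref{scale}. Along $\V$, we have $R=o(\dist(a,Y))$ for every exceptional $Y$, so (\ref{flat}) holds with $\varrho=R$. Over a member of $\U$, a definable subset of $\R^{d+1}$ of dimension at most $d$ consists of finitely many graphs of elements $k\in K_Z$. For each of these, $|k|/R$ tends to $0$ or $+\infty$. By (\ref{flat}), the subset has distance at least $R/2$ from $(a,R)$, on a member of $\V$. Lemma \ref{log} now gives the assumption.

Apply Proposition \ref{lyapunov} to $\V$. We obtain functions $m_i$, $c^i$ and $\Phi$ over a set $B_0$, which we may take of the form (\ref{basic}). By Lemma \ref{converge}, it suffices to prove that either $Z\in\F$ or $(z,r)$ maps $\F$ to $\V$. The upper bounds on $r$ hold by (\ref{gap}). The next two lemmas supply the lower bounds. In both proofs, $D$ denotes a sufficiently small member of $\F$, on which in particular $z\in Z_0$ and $r<\rho_+(z)$.

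\begin{lem}[No returns to a lower scale]\label{lower}
If $\rho$ is low, then $\{r\ge\rho(z)\}\in\F$.
\end{lem}

\pf
We may suppose $\rho>2\rho_-$, so that Proposition \ref{lyapunov} applies in polar coordinates on $D\cap\{r>\rho/2\}$. We first show that, after shrinking $D$, the set $D\cap\{r\ge\rho\}$ lies in a single slab.

Fix one of the functions $m=m_i(z,r)$. Since $\rho$ is small, Proposition \ref{lyapunov} also applies in cap coordinates $(b,u)$, giving a function $\tilde\Phi$. Let $\phi$ be the limit along $\U$ of $\tilde\Phi\big((z,\rho(z)),m(z,\rho(z))\big)$. On the cap, define
\[
\Psi=\tilde\Phi(b,f)-\phi\qquad\mbox{and}\qquad\ell=1-|u|.
\]
Both $\Psi$ and $\Psi+\ell$ are nonincreasing along curves in the cap. Put $\epsilon=\frac1{10}$. By (\ref{match}) and the monotonicity of $\tilde\Phi$ in $s$, at points of $D$ where $r=\rho$ we have
\begin{equation}\label{interface}
\ell=0,\qquad f<m~\Rightarrow~\Psi\le\epsilon,\qquad f\ge m~\Rightarrow~\Psi\ge-\epsilon.
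\end{equation}
Define a set $E\subset D$ as follows. A point with $r\ge\rho$ belongs to $E$ if $f<m$. A point with $r\le\rho$ belongs to $E$ if
\[
\Psi+\ell\le\epsilon,\qquad\mbox{and either}\quad\Psi<-\epsilon\quad\mbox{or}\quad\big(r>\rho/2\mbox{ and }f<m\big).
\]
By (\ref{interface}), the two rules agree where $r=\rho$.

We claim that $E$ is absorbing in $D$. Consider first a curve segment in the cap that starts in $E$. The inequality $\Psi+\ell\le\epsilon$ persists. If $\Psi<-\epsilon$ at the final point, then that point is in $E$. Otherwise $\Psi\ge-\epsilon$ throughout, so $\ell\le2\epsilon$, and hence $r>\rho/2$ throughout, by (\ref{match}). In that case $f<m$ holds initially, and persists by Proposition \ref{lyapunov}(a). The same persistence handles any segment in $\{r>\rho/2\}$ with both endpoints in $\{r\ge\rho\}$. Every compact segment is a finite concatenation of segments of these two kinds, because only finitely many components of the time set $\{r<\rho\}$ can meet $\{r\le\rho/2\}$. The claim follows, so $\F$ decides $E$. Repeating the argument for each $m_i$ confines $D\cap\{r\ge\rho\}$ to one slab. Let $c=c^i$ be the corresponding function.

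Now work in polar coordinates $b=(z,r)$ on this set, and put
\[
\tau=\log\big(r/\rho(z)\big)\qquad\mbox{and}\qquad v=-\ip{\nabla\tau}{\nabla c}.
\]
By (\ref{flat}), we have $|\nabla\tau|\le2/r$, so $|\tau'-v|\le2|b'+\nabla c|/r$. The function $\Theta=2\Phi(b,f)$ is continuous along curves in the slab, and decreases by at least $\int|\tau'-v|\,dt$. After adding a constant, we have $1\le\Theta\le L$ for some constant $L$. Fix an integer $q\ge L$. Then $q\log\Theta$ decreases at least as fast as $\Theta$, and its values lie in $[0,L']$, where $L'=1+q\log L$.

The function $v$ is definable. Over a member of $\U$, its sign can change only across finitely many graphs $R=k(z)$, and each ratio $k/\rho$ has a limit. We can therefore choose a constant $T>2L'$ such that $v$ has constant sign on the shell $|\tau-T|\le2L'$. If $v\le0$ there, set $\psi=\tau+q\log\Theta$, which is nonincreasing along curves in the shell. Otherwise set $\psi=\tau-q\log\Theta$, which is nondecreasing along them. In both cases $e^\psi=\Theta^{\pm q}r/\rho$ is definable, and hence so is the set
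\[
A~=~\{x\in D:r\ge\rho,~\psi>T\}.
\]
A curve in $D$ can enter or leave $A$ only where $\psi=T$, which is in the interior of the shell. Thus either $A$ or $D\setminus A$ is absorbing in $D$, and $\F$ decides $A$. On $D\setminus A$ we have $r\le e^{T+L'}\rho$. Since $\rho$ is low, we conclude $A\in\F$.
\finpf

If low elements exist, then Lemma \ref{lower} shows that $(z,r)$ maps $\F$ to $\V$. If none exists, the same conclusion holds as soon as $\{r>0\}\in\F$. One case therefore remains.

\begin{lem}[No returns to the manifold]\label{hit}
If no element is low, then $\F$ decides $Z$.
\end{lem}

\pf
Here $\rho_-=0$. If $f(z)=+\infty$ on a member of $\U$, then $x\ne z$ on a member of $\F$, and we are done. So suppose that $f$ is finite on $Z_0$. After shrinking $Z_0$ and $\rho_+$, we can arrange the following for each $i$. The derivative $\partial_Rc^i$ has constant sign on $B_0$. The function $c^i$ extends continuously to $R=0$, with values in $[-\infty,+\infty]$, by fiberwise continuity. The equation $c^i(z,0)=f(z)$ holds everywhere or nowhere on $Z_0$.

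Suppose that a curve in $D$ leaves $Z$ at time $t_0$, meaning that $r(t_0)=0$ and $r>0$ on some interval $(t_0,t_1]$. The slab index is monotone, so we may assume that it equals $i$ throughout this interval. By Proposition \ref{lyapunov}(b), the two functions
\[
(\log r)'+\partial_Rc^i/r\qquad\mbox{and}\qquad|f-c^i|/r^2
\]
are integrable on $(t_0,t_1]$. Since $\log r\to-\infty$ as $t\downarrow t_0$, the first forces $\partial_Rc^i<0$. By Lemma \ref{descent}, the velocity is locally square integrable, and
\[
r(t)^2~\le~|x(t)-x(t_0)|^2~\le~(t-t_0)\int_{t_0}^{t_1}|x'|^2 .
\]
So $1/r^2$ is not integrable, and the limit of $|f-c^i|$ as $t\downarrow t_0$ must be zero. Hence $c^i(z,0)=f(z)$ at the point $x(t_0)$, and therefore throughout $Z_0$. We deduce $c^i(z,R)<f(z)$ throughout $B_0$. Symmetrically, if a curve arrives at $Z$ through slab $i$, then $c^i(z,R)>f(z)$ throughout $B_0$.

Let $E\subset D\setminus Z$ consist of the points in those slabs for which $c^i(z,R)<f(z)$ throughout $B_0$. These slabs form an initial segment. A curve starting in $E$ thus stays in $E$ for as long as it avoids $Z$, and we have just seen that it cannot arrive at $Z$. Any curve leaving $Z$ enters $E$. Hence both $E$ and $E\cup(D\cap Z)$ are absorbing in $D$. The filter decides both sets, and so decides $Z$.
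\finpf

\noindent
This completes the induction. It proves Proposition \ref{resolved}, and with it Proposition \ref{ultra} and Theorem \ref{main}.

\begin{thebibliography}{99}\small

\bibitem{BDLS} J.~Bolte, A.~Daniilidis, A.S.~Lewis, and M.~Shiota. Clarke subgradients of stratifiable functions. {\em SIAM J. Optim.}, 18:556--572, 2007.

\bibitem{CM} T.H.~Colding and W.P.~Minicozzi II. Arnold--Thom gradient conjecture for the arrival time. {\em Comm. Pure Appl. Math.}, 72:1548--1577, 2019.

\bibitem{dacunto} D.~D'Acunto and K.~Kurdyka. Bounding the length of gradient trajectories. {\em Ann. Polon. Math.}, 127:13--50, 2021.

\bibitem{sweep} A.~Daniilidis and D.~Drusvyatskiy. Sweeping by a tame process. {\em Ann. Inst. Fourier}, 67:2201--2223, 2017.

\bibitem{diaz} M.~D\'{\i}az, P.~Izquierdo Lehmann, H.~Lu, and J.~Yang. Active set identification and rapid convergence for degenerate primal-dual problems. arXiv:2602.10436, 2026.

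\bibitem{DJK} T.~Do, A.~Jentzen, and B.~Kuckuck. On the gradient conjecture at infinity: finite spherical length for gradient trajectories of definable potentials. arXiv:2610.29211, 2026.

\bibitem{vdD} L.~van den Dries. {\em Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{vdDM} L.~van den Dries and C.~Miller. Geometric categories and o-minimal structures. {\em Duke Math. J.}, 84:497--540, 1996.

\bibitem{vdDS} L.~van den Dries and P.~Speissegger. O-minimal preparation theorems. In {\em Model Theory and Applications}, Quad. Mat. 11, pages 87--116. Aracne, 2002.

\bibitem{ident} D.~Drusvyatskiy and A.S.~Lewis. Optimality, identifiability, and sensitivity. {\em Math. Program.}, 147:467--498, 2014.

\bibitem{GS} V.~Grandjean and F.~Sanz. On restricted analytic gradients on analytic isolated surface singularities. {\em J. Differential Equations}, 255:1684--1708, 2013.

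\bibitem{kurdyka} K.~Kurdyka. On gradients of functions definable in o-minimal structures. {\em Ann. Inst. Fourier}, 48:769--783, 1998.

\bibitem{KMP} K.~Kurdyka, T.~Mostowski, and A.~Parusi\'nski. Proof of the gradient conjecture of R.~Thom. {\em Ann. of Math.}, 152:763--792, 2000.

\bibitem{KP} K.~Kurdyka and A.~Parusi\'nski. Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture. {\em Adv. Stud. Pure Math.}, 43:137--177, 2006.

\bibitem{LT} A.S.~Lewis and T.~Tian. Identifiability, the KL property in metric spaces, and subgradient curves. arXiv:2205.02868, 2022.

\bibitem{LZZ} J.~Liu, N.~Zhan, and H.~Zhao. Computing semi-algebraic invariants for polynomial dynamical systems. In {\em Proc. EMSOFT}, pages 97--106, 2011.

\bibitem{nash} J.~Nash. Analyticity of the solutions of implicit function problems with analytic data. {\em Ann. of Math.}, 84:345--355, 1966.

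\bibitem{VA} R.T.~Rockafellar and R.J-B.~Wets. {\em Variational Analysis}. Springer, 1998.

\bibitem{sanz} F.~Sanz. Non oscillating solutions of analytic gradient vector fields. {\em Ann. Inst. Fourier}, 48:1045--1067, 1998.

\end{thebibliography}
\end{document}
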